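\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}

\def\KK{\mathbb{K}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\Aff{\mathbb{A}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\ol#1{\overline{#1}}
\def\Iso{\operatorname{Iso}}
\def\Aut{\operatorname{Aut}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}
\def\ddiv{\operatorname{div}}
\renewcommand{\phi}{\varphi}

\title{Isomorphism loci of affine families}
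\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14R05, 14D06, 14C20, 14G17, 03D35}

\begin{document}

\begin{abstract}
We determine the subsets of an affine space that occur as the locus
where two families of affine varieties have isomorphic fibers.
Over any algebraically closed field, these are precisely the
recursively enumerable unions of locally closed sets, and all of them
are realized by smooth families.
As an application, we show that in every characteristic the Generic
Equivalence Theorem of Kraft and Russell holds if and only if the
ground field has infinite transcendence degree.
Moreover, isomorphy of smooth affine varieties over the algebraic
closure of a finite field turns out to be undecidable.
\end{abstract}

\maketitle

\section{Introduction}

Two families $X \to B$ and $X' \to B$ of varieties over an
algebraically closed field~$\KK$ can be compared by means of their
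{\em isomorphism locus\/}
$$
\Iso(X,X')
\ = \
\{ b \in B; \; X_{\bar b} \cong X'_{\bar b} \},
$$
where $b$ runs through all points of the scheme $B$ and
$X_{\bar b}$, $X'_{\bar b}$ are the geometric fibers.
For affine families, the isomorphisms of bounded degree contribute a
constructible set, and thus $\Iso(X,X')$ is a countable union of
locally closed sets.
The basic result on this locus is the {\em Generic Equivalence
Theorem\/} of Kraft/Russell~\cite{KrRu}: if $\KK$ has infinite
transcendence degree over its prime field and $\Iso(X,X')$ contains
all closed points, then the two families become isomorphic after a
dominant base change of finite degree.
It is used in~\cite{KrRu} for linearizing group actions and for
trivializing fibrations by affine lines and planes; see
Kaliman~\cite{Ka} for a further discussion.
Under the same assumption on $\KK$, there are related statements due to
Bogomolov/B\"ohning/Graf von Bothmer~\cite{BoBoBo} and
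Poczobut~\cite{Po}.
Kraft and Russell left open whether their theorem holds over all
algebraically closed fields, see~\cite[Sec.~2]{KrRu}.

In this article we determine all subsets of $B = \Aff^n$ that occur as
isomorphism loci of affine families.
Quantifier elimination shows that the locally closed sets making up
$\Iso(X,X')$ can be listed by an algorithm.
Our main result, Theorem~\ref{thm:main}, says that this is the only
restriction: every recursively enumerable union of locally closed
subsets of $\Aff^n$ is the isomorphism locus of two smooth affine
families with irreducible fibers.
There is no assumption on the characteristic, and the algebraic
closures of finite fields are included.

The proof passes through linear equations for polynomials $F_j$, where
each $F_j$ may depend only on a prescribed subset of the variables.
In Section~\ref{sec:systems} we write any recursively enumerable set
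as the set of parameters for which such a system is solvable, see
Proposition~\ref{prop:system}.
A precursor is the system of differential equations of
Denef/Lipshitz~\cite[Cor.~4.7]{DeLi}, which has a power series
solution over $\CC$ but none over $\ol{\QQ}$;
Popescu/Rond~\cite{PoRo} rephrase it in terms of polynomial equations
with constraints on the variables.
We need linear equations and polynomial solutions, in any
characteristic, and obtain them from standard tools of formal language
theory.

In Section~\ref{sec:sections}, solving the system becomes the problem
of extending a section of a line bundle from a subvariety.
The constraints on the variables are enforced by a nef line bundle that
is not semiample, in the spirit of the examples of Zariski~\cite{Za}
and Cutkosky~\cite{Cu} of section rings that are not finitely
generated.
Over $\ol{\FF}_p$, the existence of such a line bundle is a theorem of
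Totaro~\cite{To}.

Section~\ref{sec:cover} removes unwanted automorphisms by passing to a
covering of general type.
In Section~\ref{sec:modif} we take an $\Aff^1$-bundle over this
covering that has an affine total space, as in the constructions of
Jouanolou~\cite{Jo} and Danielewski, see~\cite{Fi}, and perform two
affine modifications in the sense of Kaliman/Zaidenberg~\cite{KaZa}.
Proposition~\ref{prop:modif} shows that the results are isomorphic if
and only if the given section extends.

The pieces are put together in Section~\ref{sec:loci}.
If $\KK$ has finite transcendence degree, then the closed points of
$\Aff^1$ form a recursively enumerable set.
This answers the question of Kraft and Russell for every field:
by Corollary~\ref{cor:generic}, generic equivalence holds over $\KK$ if
and only if the transcendence degree of $\KK$ is infinite.
In Corollary~\ref{cor:undec} we obtain that no algorithm decides
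isomorphy of smooth affine varieties over $\ol{\FF}_p$.

\tableofcontents

\section{Linear systems with constraints}
\label{sec:systems}

Throughout, $\KK$ is an algebraically closed field of arbitrary
characteristic and $K$ denotes an algebraically closed extension field
of $\KK$.
We set $B := \Aff^n = \Spec \KK[T]$ with $T = (T_1,\ldots,T_n)$.
Given a subset $\Sigma \subseteq B$ and $t \in K^n$, we write
$t \in \Sigma$ if the point of $B$ underlying $t$ belongs to $\Sigma$.

We call $\Sigma \subseteq B$ {\em recursively enumerable\/} if there
are $s = (s_1,\ldots,s_d) \in \KK^d$ and an algorithm producing a
possibly infinite list of tuples $(f_0,\ldots,f_k)$ of polynomials
$f_i \in \ZZ[S_1,\ldots,S_d,T]$, where $k$ may vary, such that $\Sigma$
is the union of the corresponding locally closed sets
$$
V(f_1(s,T),\ldots,f_k(s,T)) \setminus V(f_0(s,T))
\ \subseteq \ B.
$$

\begin{setting}
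\label{set:system}
A {\em constrained system\/} consists of subsets
$I_1,\ldots,I_r \subseteq \{1,2,3,4\}$ and polynomials
$c_{ij}, b_i \in \KK[T,x_1,\ldots,x_4]$, where $1 \le i \le e$ and
$1 \le j \le r$.
It is {\em solvable at\/} $t \in K^n$ if there are
$F_j \in K[x_l; \; l \in I_j]$ with
$$
\sum_{j=1}^r c_{ij}(t,x) F_j \ = \ b_i(t,x),
\qquad\qquad
i = 1, \ldots, e.
$$
\end{setting}

\begin{proposition}
\label{prop:system}
For every recursively enumerable $\Sigma \subseteq B$ there is a
constrained system which, for any $K$ and $t \in K^n$, is solvable at
$t$ if and only if $t \in \Sigma$ holds.
\end{proposition}

For a finite alphabet $A$, let $A^*$ be the monoid of words over $A$.
The first lemma is a known variant of Post's correspondence problem,
see~\cite{Cul,EnRo}; we include the short argument.

\begin{lemma}
\label{lem:post}
Let $L \subseteq \Delta^*$ be a recursively enumerable language.
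Then there are finite alphabets $A$, $\Gamma$, a regular language
$R \subseteq A^*$ and monoid homomorphisms
$g,h \colon A^* \to \Gamma^*$ and $\pi \colon A^* \to \Delta^*$ with
$$
L \ = \ \{\pi(w); \; w \in R, \ g(w) = h(w)\}.
$$
\end{lemma}

\begin{proof}
The language $L$ is generated by a grammar~\cite[Chap.~9]{HoUl}.
That is, we have a finite alphabet $\Gamma_0 \supseteq \Delta$, a
letter $\sigma \in \Gamma_0$ and a finite set $P$ of pairs of words
such that $L$ consists of the words over $\Delta$ obtained from
$\sigma$ by repeatedly replacing a subword $u$ with $v$, where
$(u,v) \in P$.
Set $\Gamma := \Gamma_0 \sqcup \{\#\}$ and
$A := \Gamma \sqcup P \sqcup \ol{\Delta} \sqcup \{\alpha,\omega\}$,
where $\ol{\Delta}$ is a copy of $\Delta$.
Writing $1$ for the empty word, define
$$
\begin{array}{c|ccccc}
 & a \in \Gamma & (u,v) \in P & \bar a \in \ol{\Delta} & \alpha & \omega
\\
\hline
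g & a & u & a & 1 & \#
\\
h & a & v & 1 & \sigma\# & 1
\\
\pi & 1 & 1 & a & 1 & 1
\end{array}
$$
Let $R$ consist of the words
$w = \alpha \, z_1 \# \cdots z_k \# \, \bar z \, \omega$ with
$z_i \in (\Gamma_0 \sqcup P)^*$ and $z \in \Delta^*$.
For such a word we have $\pi(w) = z$ and
$$
g(w) \ = \ g(z_1) \# \cdots g(z_k) \# z \#,
\qquad\qquad
h(w) \ = \ \sigma \# h(z_1) \# \cdots h(z_k) \#.
$$
Thus $g(w) = h(w)$ means $g(z_1) = \sigma$, $g(z_{i+1}) = h(z_i)$ and
$z = h(z_k)$.
Each $h(z_i)$ arises from $g(z_i)$ by finitely many replacements, and
every single replacement is of this form.
\end{proof}

A map $\phi \colon A^* \to \Omega$ to a commutative ring is called
{\em recognizable\/} if there are a monoid homomorphism $M$ from $A^*$
to a matrix ring over $\Omega$, a row $\rho$ and a column~$v$ such that
$\phi(w) = \rho M(w) v$ holds for all $w$, see~\cite{BeRe}.
Taking direct sums and tensor products of matrices, one sees that the
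recognizable maps form an $\Omega$-algebra under the pointwise
operations.
They are stable under composition with monoid homomorphisms on the one
side and ring homomorphisms on the other.
The characteristic function $\chi_R$ of a regular language $R$ is
recognizable: use the transition matrices of a deterministic automaton.

\begin{lemma}
\label{lem:series}
For every recursively enumerable $\Sigma \subseteq B$ there are a
finite alphabet $A$ and recognizable maps
$\phi \colon A^* \to \KK[T]$ and $\psi \colon A^* \to \KK[T,\zeta]$
such that for any $t \in K^n$ we have
$$
t \in \Sigma
\quad \iff \quad
\phi(w)(t) \ne 0 \text{ and } \psi(w)(t,\zeta) = 0 \in K[\zeta]
\text{ for some } w \in A^*.
$$
\end{lemma}

\begin{proof}
Let $\Delta$ consist of two separators $\#_0$, $\#_1$ and one letter
for each of the elements $-1,s_1,\ldots,s_d,T_1,\ldots,T_n,\zeta$.
For a word $m$ without separators, let $[m] \in \KK[T,\zeta]$ be the
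product of its letters.
Write any $z \in \Delta^*$ as
$z = m_1 \#_{i_1} \cdots m_k \#_{i_k} m_{k+1}$ with such words $m_j$
and set
$$
\eta_i(z) \ := \ \sum_{j; \; i_j = i} [m_j],
\qquad\qquad i = 0,1.
$$
The map $\eta_i$ is recognizable.
Indeed, start with the row $(0,1,1)$ and let the letters act linearly
from the right, sending $(a,c,1)$ to $(a+c,1,1)$ in the case of $\#_i$,
to $(a,1,1)$ in the case of the other separator, and to
$(a,[\lambda]c,1)$ for any further letter~$\lambda$.
Then $\eta_i(z)$ is the first entry of the final row.

For each tuple $(f_0,\ldots,f_k)$ of the list defining $\Sigma$, expand
the $f_i$ as sums of monomials with coefficients $\pm 1$.
This produces algorithmically a word $z \in \Delta^*$ with
$$
\eta_0(z) \ = \ f_0(s,T),
\qquad\qquad
\eta_1(z) \ = \ f_1(s,T) \zeta + \ldots + f_k(s,T) \zeta^k.
$$
These words form a recursively enumerable language $L$.
Choose $A,\Gamma,R,g,h,\pi$ for $L$ as in Lemma~\ref{lem:post}.
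Write $\Gamma = \{\gamma_1,\ldots,\gamma_q\}$ and consider
$$
\kappa \colon \Gamma^* \ \to \ \KK[\zeta],
\qquad\qquad
\gamma_{i_1} \cdots \gamma_{i_k}
\ \mapsto \
\sum_{j=1}^k \zeta^{(j-1)q+i_j}.
$$
This map is injective.
It is recognizable: start with $(0,1)$ and let $\gamma_i$ send $(a,c)$
to $(a+\zeta^i c,\zeta^q c)$.
Now set $\psi_1 := \eta_1 \circ \pi$ and
$\psi_2 := \kappa \circ g - \kappa \circ h$.
Then the maps
$$
\phi \ := \ \chi_R \cdot (\eta_0 \circ \pi)\vert_{\zeta = 1},
\qquad\qquad
\psi \ := \ \psi_1\vert_{\zeta \mapsto \zeta^2}
+ \zeta \cdot \psi_2\vert_{\zeta \mapsto \zeta^2}
$$
are as wanted, because $\psi(w)(t,\zeta)$ vanishes if and only if
$\psi_1(w)(t,\zeta)$ and $\psi_2(w)$ do so.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:system}]
Take $\phi$ and $\psi$ as in Lemma~\ref{lem:series} and write
$A = \{1,\ldots,m-1\}$ with $m \ge 2$.
Passing to a direct sum, we obtain $k \times k$ matrices
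$M_1,\ldots,M_{m-1}$, rows $\rho_0$, $\rho_1$ and a column $v$ over
$\KK[T,\zeta]$ with
$$
\phi(w) \ = \ \rho_0 M(w) v,
\qquad\qquad
\psi(w) \ = \ \rho_1 M(w) v.
$$
From now on we substitute $T = t \in K^n$.
As for regular sequences~\cite{AlSh}, we encode words by integers.
Let $M_0$ be the unit matrix and define columns $v_a$, where
$a \in \ZZ_{\ge 0}$, by
$$
v_0 \ := \ v,
\qquad\qquad
v_{ma+i} \ := \ M_i v_a
\quad \text{for } 0 \le i < m.
$$
The $v_a$ are precisely the columns $M(w)v$ with $w \in A^*$.
Consider the $K[\zeta,x]$-linear map
$$
\Lambda \colon K[\zeta,x,y]^k \ \to \ K[\zeta,x],
\qquad\qquad
y^a U \ \mapsto \ U v_a
\quad \text{for rows } U \in K[\zeta,x]^k.
$$
For a polynomial $G = \sum g_a u^a \in K[u]$, set
$\widehat{G} := G(y) \rho_0 + x G(xy) \rho_1$.
Then we have
$$
\Lambda(\widehat{G})
\ = \
\sum_a g_a \, \rho_0 v_a \ + \ \sum_a g_a \, \rho_1 v_a \, x^{a+1}.
$$
Recall $\rho_0 v_a \in K$ and $\rho_1 v_a \in K[\zeta]$.
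Comparing coefficients of $x$, we see that there is a $G$ with
$\Lambda(\widehat{G}) = 1$ if and only if some $a$ satisfies
$\rho_0 v_a \ne 0$ and $\rho_1 v_a = 0$.
The latter means $t \in \Sigma$.

Next we eliminate $\Lambda$.
This map annihilates all the elements $y^{ma+i}U - y^a U M_i$.
Since $a < ma+i$ holds unless $a = i = 0$, every element of
$K[\zeta,x,y]^k$ is congruent modulo their span to a row not depending
on $y$.
Consequently, $\Lambda(\widehat{G}) = 1$ holds if and only if there are
rows $U \in K[\zeta,x]^k$ and $H_0,\ldots,H_{m-1} \in K[\zeta,x,u]^k$
with
\begin{equation}
\label{eq:functional}
\widehat{G}
\ = \
U + \sum_{i=0}^{m-1}
\left( y^i H_i(\zeta,x,y^m) - H_i(\zeta,x,y) M_i \right),
\qquad\qquad
Uv \ = \ 1.
\end{equation}

Finally, we eliminate the substitutions.
Each of them is of the form $F\vert_{u = f}$, where $F$ is $G$ or an
entry of some $H_i$ and $f$ is one of $y$, $xy$, $y^m$.
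Replace it in~\eqref{eq:functional} with a new unknown
$F' \in K[\zeta,x,y]$ and add the equation $F - F' = (u-f)F''$ with a
further unknown $F'' \in K[\zeta,x,y,u]$.
This equation is solvable precisely for $F' = F\vert_{u=f}$.
With $(x_1,\ldots,x_4) := (\zeta,x,y,u)$, we arrive at a constrained
system whose coefficients are polynomials over $\KK$ in $t$ and the
$x_l$.
\end{proof}

\section{Extending sections}
\label{sec:sections}

Here we translate a constrained system into an extension problem on the
total space of a vector bundle.
The geometric input is the following.

\begin{lemma}
\label{lem:nef}
There are a smooth projective variety $Y_1$ over $\KK$ of positive
dimension, a closed point $o_1 \in Y_1$ and line bundles $\cL$, $\cA$
on $Y_1$ such that
\begin{enumerate}
\item
for every $a \ge 1$, all global sections of $\cL^a$ vanish at $o_1$,
\item
for every $a \ge 0$, the bundle $\cL^a \otimes \cA$ is globally
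generated.
\end{enumerate}
\end{lemma}

\begin{proof}
We need a smooth projective variety $Y_1$ with a nef line bundle $\cL$
that is not semiample.
In characteristic zero, take a line bundle of degree zero and infinite
order on an elliptic curve.
For any prime $p$, Totaro~\cite{To} constructed a nef line bundle on a
smooth projective surface over $\ol{\FF}_p$ that is not semiample, see
also~\cite{SaTa}; in characteristic $p$, we extend the scalars of this
example to $\KK$.

The stable base locus of $\cL$ is not empty, and any closed point $o_1$
in it satisfies~(i).
Fix a very ample line bundle on $Y_1$.
By Fujita's vanishing theorem~\cite{Fu}, which holds in any
characteristic, it has a power $\cA$ such that the tensor product of
$\cA$ with any nef line bundle is $0$-regular in the sense of
Castelnuovo--Mumford.
This gives~(ii).
\end{proof}

\begin{setting}
\label{set:bundle}
Consider a constrained system as in Setting~\ref{set:system}.
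With the data of Lemma~\ref{lem:nef}, set
$$
\nu \ := \ 4+r+e,
\qquad
Y \ := \ Y_1^{\nu},
\qquad
o \ := \ (o_1,\ldots,o_1) \ \in \ Y.
$$
Let $\cL_l$, $\cA_l$ be the pullbacks of $\cL$, $\cA$ from the $l$-th
factor.
Fix a very ample line bundle $\cH$ on $Y$ and define
$$
\cN \ := \ \cH^{-2},
\qquad
\cM_j \ := \ \bigotimes_{l \in I_j} \cA_l
\ \text{ for } 1 \le j \le r,
\qquad
\cM_{r+i} \ := \ \cL_1
\ \text{ for } 1 \le i \le e.
$$
Let $\cE_1,\ldots,\cE_\nu$ be the line bundles
$\cL_1,\ldots,\cL_4, \cM_1 \otimes \cN^{-1},\ldots,
\cM_{r+e} \otimes \cN^{-1}$ and consider the vector bundle
$$
Z_0 \ := \ \Spec_Y \Sym(\cE_1 \oplus \ldots \oplus \cE_\nu).
$$
We denote all pullbacks of $\cN$ again by $\cN$.
Trivialize the fibers of $\cL_l$, $\cA_l$, $\cH$ at $o$.
Then the fiber $\Phi \subseteq Z_0$ over $o$ is an affine space with
coordinates $x_1,\ldots,x_4,w_1,\ldots,w_{r+e}$, and sections of $\cN$
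over $\Phi$ are polynomials.
We define a closed subvariety $W \subseteq \Phi \times B$ and a section
$\beta$ of $\cN$ over $W$ by
$$
W \ := \
V\Bigl( w_j - \sum_{i=1}^e c_{ij} w_{r+i}; \; 1 \le j \le r \Bigr),
\qquad\qquad
\beta \ := \ \sum_{i=1}^e b_i w_{r+i}.
$$
Observe that $W \cong \Aff^{4+e} \times B$ holds over $B$.
For $t \in K^n$, we write $W_t$ and $\beta_t$ for the fibers over $t$,
and we tacitly extend the scalars of all other data to $K$.
\end{setting}

\begin{proposition}
\label{prop:extend}
In Setting~\ref{set:bundle}, the constrained system is solvable at
$t \in K^n$ if and only if $\beta_t$ is the restriction of an element
of $\Gamma(Z_0,\cN)$.
\end{proposition}

\begin{proof}
Grade $\Gamma(Z_0,\cN)$ by the total degree in $w_1,\ldots,w_{r+e}$.
The ideal of $W_t$ is homogeneous and $\beta_t$ is of degree one.
Hence, if $\beta_t$ extends at all, then it extends to a section of
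degree one.
We have
$$
\Gamma(Z_0,\cN)_1
\ = \
\bigoplus_{j=1}^{r+e} \ \bigoplus_{a \in \ZZ_{\ge 0}^4}
\Gamma(Y, \cM_j \otimes \cL_1^{a_1} \otimes \cdots \otimes \cL_4^{a_4}),
$$
and an element $f$ of the summand indexed by $(j,a)$ restricts to
$f(o) x^a w_j$ on $\Phi$.

We apply the K\"unneth formula and Lemma~\ref{lem:nef}.
If $j \le r$ holds and $a_l = 0$ for all $l \not\in I_j$, then the line
bundle in question is an exterior product of globally generated ones.
In all other cases, one of its factors is a positive power of $\cL$,
and thus all its sections vanish at $o$.
So, the restrictions of the sections of degree one to $\Phi$ are
precisely the polynomials
$$
F_1w_1 + \ldots + F_rw_r,
\qquad\qquad
F_j \ \in \ K[x_l; \; l \in I_j].
$$
On $W_t$, such a polynomial equals
$\sum_i (\sum_j c_{ij}(t,x) F_j) w_{r+i}$.
As $x_1,\ldots,x_4$ and the $w_{r+i}$ are coordinates on $W_t$,
comparing with $\beta_t$ gives the assertion.
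\end{proof}

\section{A covering of general type}
\label{sec:cover}

The variety $Z_0$ has many automorphisms.
We replace it with a covering that has only finitely many, taking care
that nothing changes along $\Phi$.
Let $\ol{Z}_0$ be the fiber product over $Y$ of the $\PP^1$-bundles
compactifying $\Spec_Y \Sym(\cE_k)$, where $1 \le k \le \nu$, and let
$D_k \subseteq \ol{Z}_0$ be the divisor at infinity of the $k$-th
factor.
Thus, $Z_0$ is the complement of $D_1 \cup \ldots \cup D_\nu$.

\begin{proposition}
\label{prop:cover}
In Setting~\ref{set:bundle}, there is a finite Galois covering
$\tau \colon \ol{Z} \to \ol{Z}_0$, of degree invertible in $\KK$, with
the following properties.
\begin{enumerate}
\item
The variety $\ol{Z}$ is smooth and irreducible, and its canonical
bundle is ample.
\item
The covering $\tau$ is \'etale over $\Phi$.
\item
Every invertible regular function on $\tau^{-1}(Z_0)$ is constant, also
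after extending the scalars to $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
On the $k$-th factor we have homogeneous coordinates $z_{k0}$ and
$z_{k1}$, which are sections of $\cO(D_k)$ and
$\cO(D_k) \otimes \cE_k^{-1}$ respectively, with $D_k = V(z_{k0})$.
Fix a prime $\ell \ge 5$ different from the characteristic.
Since $D_1 + \ldots + D_\nu$ is ample over $Y$, the line bundle
\begin{equation}
\label{eq:canonical}
\cO((\ell-3)(D_1 + \ldots + D_\nu))
\otimes \omega_Y \otimes \cE_1 \otimes \cdots \otimes \cE_\nu
\otimes \cH^{(\ell-1)\nu m}
\end{equation}
on $\ol{Z}_0$ is ample for large $m$.
Enlarging $m$ further, we find sections
$$
g_k \in \Gamma(Y,\cH^{\ell m} \otimes \cE_k^\ell),
\qquad
h_k \in \Gamma(Y,\cH^{\ell m}),
\qquad
g_k(o) = 0,
\qquad
h_k(o) \ne 0,
$$
such that at every point of $Y$, those of the $2\nu$ sections that
vanish have linearly independent differentials.
At $o$, this is possible because of $\nu \le \dim Y$.
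Away from $o$ it follows from Bertini's theorem, as for large $m$ the
sections vanishing at $o$ define an immersion of $Y \setminus \{o\}$.
Set
$$
\sigma_k \ := \ h_k z_{k0}^\ell + g_k z_{k1}^\ell
\ \in \
\Gamma(\ol{Z}_0, (\cO(D_k) \otimes \cH^m)^\ell).
$$

We claim that at any point of $\ol{Z}_0$, those of the sections
$\sigma_k$, $z_{k0}$ that vanish have linearly independent
differentials.
Work in a local trivialization near the image point $y \in Y$ and
fix $k$.
If the point is not on $D_k$, then $\sigma_k = h_k + g_k z^\ell$ holds
with the $k$-th fiber coordinate $z$.
If this vanishes, then either its derivative by $z$ is nonzero, or we
have $g_kz = h_k = 0$ and $d\sigma_k = dh_k + z^\ell dg_k$.
If the point is on $D_k$, then $\sigma_k = g_k + h_k \xi^\ell$ holds
with a fiber coordinate $\xi$ defining $D_k$.
The differentials to consider are then $d\xi$ and, if $g_k(y)=0$, also
$d\sigma_k = dg_k$.
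So, each $k$ contributes at most one differential involving a fiber
direction, namely the $k$-th one.
Besides that, it contributes at most one nonzero combination of the
differentials of those of $g_k$, $h_k$ that vanish at $y$.
The claim follows.

Let $\tau \colon \ol{Z} \to \ol{Z}_0$ be the finite flat covering
obtained by extracting $\ell$-th roots of $\sigma_1,\ldots,\sigma_\nu$.
By the claim, $\ol{Z}$ and the $\tau^{-1}(D_k)$ are smooth.
Moreover, on $\ol{Z}_0$ as well as on each $D_k$, the divisors of
$\sigma_1,\ldots,\sigma_\nu$ are nonzero, reduced and pairwise without
common components.
Kummer theory shows that $\ol{Z}$ and the $\tau^{-1}(D_k)$ are
irreducible and that $\tau$ is Galois of degree $\ell^\nu$.
By the ramification formula, $\omega_{\ol{Z}}$ is the pullback
of~\eqref{eq:canonical}.
This proves~(i).
On $\Phi$, the section $\sigma_k$ is the nonzero constant $h_k(o)$,
which gives~(ii).

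We turn to~(iii).
The divisor of an invertible function $f$ on $\tau^{-1}(Z_0)$ is of the
form $\sum n_k \tau^*D_k$.
A curve in $\ol{Z}$ lying over a fiber of the $k$-th ruling has
positive intersection number with $\tau^*D_k$ and intersection number
zero with the other $\tau^*D_j$.
Hence all $n_k$ vanish and $f$ is constant.
\end{proof}

\section{Affine modifications}
\label{sec:modif}

We briefly recall affine modifications from~\cite{KaZa}.
Let $U$ be a smooth irreducible affine variety, $D \subseteq U$ a
smooth divisor and $S \subseteq D$ a smooth closed subscheme of
codimension at least two in $U$.
The {\em affine modification\/} of $U$ along $D$ with center $S$ is the
complement of the proper transform of $D$ in the blow up of $U$ at $S$.
If $z$ is a local equation of $D$ and $z,y_1,\ldots,y_k$ are local
coordinates cutting out $S$, then it is obtained by adjoining
$y_1/z,\ldots,y_k/z$.
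In particular, it is smooth, irreducible and affine, it coincides with
$U$ over $U \setminus D$, and its image in $U$ is
$(U \setminus D) \cup S$.
The local description also shows that if $U$, $D$ and $S$ are smooth
over a base, then so is the modification, and forming it commutes with
passing to the fibers.

\begin{setting}
\label{set:modif}
We keep the notation of Setting~\ref{set:bundle} and
Proposition~\ref{prop:cover}.
Choose $f_0,f_1 \in \Gamma(Y,\cH)$ with $f_0(o) \ne 0$ such that
$V(f_0,f_1)$ is of codimension two.
Set
$$
Y^\circ \ := \ Y \setminus V(f_0,f_1),
\qquad
Q \ := \ \{(y,[q_0,q_1]) \in Y \times \PP^1; \;
q_0f_1(y) \ne q_1f_0(y)\}.
$$
As the complement of an ample divisor, $Q$ is affine.
The projection $Q \to Y^\circ$ is the pullback under $[f_0,f_1]$ of the
complement of the diagonal in $\PP^1 \times \PP^1$, which is a torsor
under $\cO(-2)$ over $\PP^1$.
Thus, $Q \to Y^\circ$ is a torsor under the line bundle~$\cN$.
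Let $Z \subseteq \tau^{-1}(Z_0)$ be the open subset lying over
$Y^\circ$ and set
$$
V \ := \ Z \times_{Y^\circ} Q.
$$
Then $V \to Z$ is a torsor under $\cN$.
Since $Z \to Y^\circ$ is an affine morphism, $V$ is a smooth
irreducible affine variety.

Let $\ol{C}$ be a smooth projective curve of genus at least two and
$C \subseteq \ol{C}$ a nonempty affine open subset.
The variety $P := \ol{Z} \times \ol{C}$ has an ample canonical bundle.
Therefore its automorphism group scheme is finite, see~\cite{MaLe} for
arbitrary characteristic; in particular, extending the scalars to $K$
produces no new automorphisms.
Fix a closed point $(z_*,c_*) \in Z \times C$ with trivial stabilizer
in $\Aut(P)$ such that $z_*$ does not lie over $o$.

Let $\widetilde{W} \subseteq Z \times B$ be the inverse image of $W$.
By Proposition~\ref{prop:cover}~(ii), it is smooth over $B$.
The choice of a point of $Q$ over $o$ defines a section $\theta$ of
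$V \times B \to Z \times B$ over $\widetilde{W}$.
Translating by the pullback of $\beta$, we obtain a second section
$\theta' := \theta + \beta$.
With the fiber $V_* \subseteq V$ over $z_*$, consider the closed
subschemes
$$
S \ := \ \theta(\widetilde{W}) \sqcup (V_* \times B),
\qquad\qquad
S' \ := \ \theta'(\widetilde{W}) \sqcup (V_* \times B)
$$
of $V \times B$.
We define $X$ and $X'$ to be the affine modifications of
$V \times B \times C$ along $V \times B \times \{c_*\}$ with centers
$S \times \{c_*\}$ and $S' \times \{c_*\}$ respectively.
Then $X \to B$ and $X' \to B$ are smooth affine morphisms with
geometrically irreducible fibers.
\end{setting}

\begin{proposition}
\label{prop:modif}
In Setting~\ref{set:modif}, the following statements are equivalent for
every $t \in K^n$.
\begin{enumerate}
\item
The $K$-varieties $X_t$ and $X'_t$ are isomorphic.
\item
The section $\beta_t$ is the restriction of an element of
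$\Gamma(Z_0,\cN)$.
\end{enumerate}
\end{proposition}

The first of the two lemmas needed for the proof starts with the usual
cancellation argument via pluricanonical forms, compare~\cite{IiFu}.
We write $C^\circ := C \setminus \{c_*\}$.

\begin{lemma}
\label{lem:descend}
Every isomorphism $\alpha \colon X_t \to X'_t$ commutes with the
projections $\pi \colon X_t \to P$ and $\pi' \colon X'_t \to P$.
\end{lemma}

\begin{proof}
Both $X_t$ and $X'_t$ are birational over $P$ to $P \times \PP^1$.
So $\alpha$ defines a birational self map of $P \times \PP^1$.
Set $\delta := \dim P$.
As $\Omega^\delta_{P \times \PP^1}$ is the direct sum of the pullback
of $\omega_P$ and $\Omega_P^{\delta-1} \boxtimes \omega_{\PP^1}$, we
have
$$
\Gamma(P \times \PP^1,(\Omega^\delta_{P \times \PP^1})^{\otimes m})
\ = \
\Gamma(P,\omega_P^m)
\qquad \text{for all } m \ge 1.
$$
A birational self map of a smooth projective variety is defined outside
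a set of codimension two, and hence it preserves the left hand side.
The quotients of the forms on the right hand side generate the field
$K(P)$.
Thus, there is a birational self map $\gamma$ of $P$ with
$\pi' \circ \alpha = \gamma \circ \pi$.
It is an automorphism, because $\omega_P$ is ample.

The morphisms $\pi$ and $\pi'$ have the same image, namely
$$
(Z \times C^\circ)
\ \cup \
\bigl( (\widetilde{W}_t \sqcup \{z_*\}) \times \{c_*\} \bigr).
$$
This set is stable under $\gamma$.
Its interior in $P$ is $Z \times C^\circ$, and thus also the second
part of the union is stable under $\gamma$.
Since $\widetilde{W}_t$ is of pure dimension $4+e$, the only isolated
point of that part is $(z_*,c_*)$.
So $\gamma$ fixes $(z_*,c_*)$ and is the identity.
\end{proof}

\begin{lemma}
\label{lem:translation}
Over $K$, every automorphism of $V \times C^\circ$ commuting with the
projection onto $Z \times C^\circ$ is the translation by an element of
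$\Gamma(Z,\cN) \otimes \Gamma(C^\circ,\cO)$.
\end{lemma}

\begin{proof}
An automorphism of an $\Aff^1$-bundle over an integral base is affine
linear along the fibers, and its linear part is an invertible function
$u$ on the base.
The complement of $Z$ in $\tau^{-1}(Z_0)$ is of codimension two.
Thus, by Proposition~\ref{prop:cover}~(iii), the function $u$ is
constant on $Z \times \{c\}$ for every closed point $c \in C^\circ$.
Assume that this constant differs from one.
Then the automorphism has exactly one fixed point in each fiber over
$Z \times \{c\}$, and these points form a section of $V \to Z$.
Hence $Z$ is a closed subvariety of $V$ and thus affine.
On the other hand, $Y^\circ$ contains a complete curve.
Embedding it into $Z_0$ by the zero section and taking the inverse
image under $\tau$, we obtain a complete curve in $Z$, a contradiction.
So $u = 1$ holds and the automorphism is the translation by a section
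of $\cN$ over $Z \times C^\circ$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:modif}]
Assume that $\beta_t$ extends to $h \in \Gamma(Z_0,\cN)$.
Translation by $\tau^*h$ is an automorphism of $V$ that maps
$\theta(\widetilde{W}_t)$ onto $\theta'(\widetilde{W}_t)$ and leaves
$V_*$ invariant.
Thus it maps $S_t$ onto $S'_t$ and lifts to an isomorphism
$X_t \to X'_t$.

Conversely, let $\alpha \colon X_t \to X'_t$ be an isomorphism.
Over $C^\circ$, both varieties equal $V \times C^\circ$.
By Lemmas~\ref{lem:descend} and~\ref{lem:translation}, the map $\alpha$
is given there as the translation by a finite sum
$$
h \ = \ \sum_i h_i \otimes a_i,
\qquad\qquad
h_i \in \Gamma(Z,\cN),
\quad
a_i \in \Gamma(C^\circ,\cO).
$$
Fix a local parameter of $C$ at $c_*$, let $a_{i0} \in K$ be the
constant term of the Laurent expansion of $a_i$, and set
$h_* := \sum a_{i0} h_i \in \Gamma(Z,\cN)$.

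Let $z \in \widetilde{W}_t$ be a closed point.
The local equations of $S_t \subseteq V$ vanish identically along the
curve $\{\theta(z)\} \times C$.
Thus, this curve lifts to a morphism $C \to X_t$.
Composing with $\alpha$ and the projection $X'_t \to V$ gives a
morphism
$$
\lambda \colon C \ \to \ V,
\qquad\qquad
\lambda(c) \ = \ \theta(z) + h(z,c)
\quad \text{for } c \in C^\circ.
$$
By continuity, $\lambda(c_*)$ lies over $z$.
Moreover, it lies in $S'_t$, because the fiber of $X'_t$ over $c_*$ is
mapped to $S'_t$.
We conclude $\lambda(c_*) = \theta(z) + \beta_t(\tau(z))$.
In other words, the function $c \mapsto h(z,c)$ is regular at $c_*$ and
takes the value $\beta_t(\tau(z))$ there.
Its constant term is $h_*(z)$.
As $\widetilde{W}_t$ is reduced, we obtain that $h_*$ restricts to
$\tau^*\beta_t$ on $\widetilde{W}_t$.

The sets $Z$ and $\widetilde{W}_t$ are invariant under the Galois group
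of $\tau$, whose order is invertible in $K$.
Averaging $h_*$ over this group gives a section of $\cN$ over $\tau(Z)$
that restricts to $\beta_t$.
It extends to $Z_0$, since $Z_0$ is smooth and
$Z_0 \setminus \tau(Z)$ is of codimension two.
\end{proof}

\section{Isomorphism loci}
\label{sec:loci}

We come to the main result and its applications.
By the Nullstellensatz, two affine schemes of finite type over an
algebraically closed field are isomorphic as soon as they become so
over some extension field.
Thus, for affine morphisms $X \to B$ and $X' \to B$ of finite type and
any $t \in K^n$, we have $t \in \Iso(X,X')$ if and only if $X_t$ and
$X'_t$ are isomorphic over $K$.

\begin{theorem}
\label{thm:main}
Let $\KK$ be any algebraically closed field and $\Sigma$ a subset of
the scheme $B = \Aff^n_\KK$.
Then the following statements are equivalent.
\begin{enumerate}
\item
The set $\Sigma$ is recursively enumerable.
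\item
We have $\Sigma = \Iso(X,X')$ with smooth affine morphisms $X \to B$
and $X' \to B$ having geometrically irreducible fibers.
\item
We have $\Sigma = \Iso(X,X')$ with affine morphisms $X \to B$ and
$X' \to B$ of finite type.
\end{enumerate}
\end{theorem}

\begin{example}
For $\KK = \CC$, each of the following sets of closed points of the
affine line is the isomorphism locus of two smooth affine families:
the prime numbers, the rational numbers, the algebraic integers, the
algebraic numbers.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume~(i).
Take a constrained system for $\Sigma$ as provided by
Proposition~\ref{prop:system} and let $X$, $X'$ be the associated
families of Setting~\ref{set:modif}.
By Propositions~\ref{prop:extend} and~\ref{prop:modif}, the fibers
$X_t$ and $X'_t$ are isomorphic if and only if the system is solvable
at $t$, which in turn means $t \in \Sigma$.
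This gives~(ii).
The implication ``(ii)$\Rightarrow$(iii)'' is clear.

Assume~(iii).
Present the coordinate rings of $X$ and $X'$ over $\KK[T]$ by finitely
many generators and relations and let $s \in \KK^d$ be the tuple of all
coefficients of the relations.
An isomorphism $X_t \to X'_t$ is given by two polynomial maps between
the ambient affine spaces that respect the ideals of relations and are
inverse to each other modulo these ideals.
These are finitely many ideal memberships, each of which is witnessed
by a linear combination of the relations.
Fix $m$ and require the maps and the coefficients of these combinations
to be polynomials of degree at most $m$.
The existence of such data is expressed by a formula in $(s,t)$ in the
language of rings, which can be written down algorithmically from~$m$.
Effective quantifier elimination for algebraically closed
fields~\cite[Chap.~9]{FrJa} converts it into a finite disjunction of
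conditions
$$
f_0(s,t) \ne 0,
\qquad
f_1(s,t) = \ldots = f_k(s,t) = 0,
\qquad\qquad
f_i \in \ZZ[S_1,\ldots,S_d,T].
$$
Letting $m$ run through the positive integers, we obtain~(i).
\end{proof}

\begin{corollary}
\label{cor:generic}
For an algebraically closed field $\KK$ of arbitrary characteristic,
the following statements are equivalent.
\begin{enumerate}
\item
The transcendence degree of $\KK$ over its prime field is infinite.
\item
Any two affine morphisms of $\KK$-varieties with a common irreducible
base and isomorphic fibers over each closed point become isomorphic
after a dominant base change of finite degree.
\item
Any two smooth affine morphisms $X \to \Aff^1$ and $X' \to \Aff^1$ with
geometrically irreducible fibers and $X_t \cong X'_t$ for all
$t \in \KK$ have isomorphic geometric generic fibers.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication ``(i)$\Rightarrow$(ii)'' is the Generic Equivalence
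Theorem~\cite[Sec.~2]{KrRu}, see also~\cite{Ka}, and
``(ii)$\Rightarrow$(iii)'' is clear.
Assume that $\KK$ has a finite, possibly empty, transcendence basis
$s = (s_1,\ldots,s_d)$ over its prime field.
List all pairs $(f_0,f_1)$, where $f_1 \in \ZZ[S_1,\ldots,S_d][T]$ is
of positive degree in $T$ and $f_0$ is its leading coefficient.
Let $\Sigma \subseteq \Aff^1$ be the corresponding recursively
enumerable set.
Every element of $\KK$ is a zero of some $f_1(s,T)$ with
$f_0(s) \ne 0$, and no such polynomial vanishes at the generic point.
Hence $\Sigma$ is the set of closed points of $\Aff^1$.
The families provided by Theorem~\ref{thm:main} for $\Sigma$
violate~(iii).
\end{proof}

\begin{corollary}
\label{cor:undec}
For every prime $p$ there are smooth affine morphisms $X \to \Aff^1$
and $X' \to \Aff^1$ over $\ol{\FF}_p$ with geometrically irreducible
fibers such that no algorithm decides, for given $t \in \ol{\FF}_p$,
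whether $X_t$ and $X'_t$ are isomorphic.
\end{corollary}

\begin{proof}
Choose a set $\Pi$ of primes different from $p$ that is recursively
enumerable but not decidable.
Apply Theorem~\ref{thm:main} to the union $\Sigma$ of the sets
$V(1+T+\ldots+T^{q-1})$, where $q \in \Pi$.
Given a prime $q \ne p$, one can compute a root of unity
$t \in \ol{\FF}_p$ of order $q$, and we have $t \in \Sigma$ if and only
if $q \in \Pi$ holds.
\end{proof}

\begin{remark}
In our construction, both families depend on the parameter through the
subvariety $W_t$.
So Theorem~\ref{thm:main} makes no statement about which loci occur
when one of the two families is required to be constant.
The relative dimension of $X$ and $X'$ is large, and we have not tried
to reduce it.
\end{remark}

\end{document}
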